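\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\C}{\mathbb C}
\newcommand{\cV}{\mathcal V}\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}\newcommand{\cW}{\mathcal W}\newcommand{\cF}{\mathcal F}
\newcommand{\gS}{\mathfrak S}\newcommand{\ssw}{{\bf sw}}\newcommand{\tX}{\tilde X}
\newcommand{\gsub}[1]{\par\medskip\refstepcounter{subsection}\noindent{\bf\thesubsection\quad#1}\quad}

\begin{document}

\title{Seiberg--Witten invariants bound the geometric genus\\ up to a factor of two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $(X,0)$ be a normal surface singularity whose link is a rational homology sphere. We prove that the geometric genus of its universal abelian cover is at most twice the sum of the normalized Seiberg--Witten invariants of the link. Nothing is assumed about the analytic structure or the shape of the graph. For integral homology spheres this is the inequality conjectured by N\'emethi and Nicolaescu, up to the factor two. The proof works in every characteristic, and in this generality the bound is optimal. We also find integral homology spheres for which no complex singularity reaches the conjectured value, and no Gorenstein one has maximal geometric genus.
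\end{abstract}

\section{Introduction}

The purpose of this article is to prove an inequality between the geometric genus of a normal surface singularity and the Seiberg--Witten invariants of its link which holds for every analytic structure.

We start with some notation. Let $(X,0)$ be a complex normal surface singularity with geometric genus $p_g$, whose link $M$ is a rational homology sphere. Let $K$ be the canonical class of a resolution, and $\#\cV$ the number of exceptional curves. Following the work of Fintushel--Stern \cite{FS} and Neumann--Wahl \cite{NW1} on the Casson invariant, N\'emethi and Nicolaescu \cite{NN} conjectured that
\begin{equation}
p_g\le \ssw^0_M(\sigma_{can})-\frac{K^2+\#\cV}{8},\tag{$*$}
\end{equation}
with equality for $\Q$--Gorenstein singularities.

Much has been learned since. The inequality holds for almost rational graphs \cite{N1}. Equality holds for splice quotients \cite{NO1}, and so does its analogue for the other $spin^c$ structures \cite{BN}. In the other direction, Luengo, Melle and N\'emethi \cite{LMN} found superisolated singularities which violate $(*)$, all with $H_1(M,\Z)\neq0$. They also showed that equality can fail for Gorenstein singularities with $H_1(M,\Z)=0$. To our knowledge, the inequality itself is open for integral homology spheres.

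There is a topological upper bound valid for all graphs, given by path lattice cohomology \cite{N2,NS}. It is a minimum over computation sequences, and it is hard to evaluate. We show that the Seiberg--Witten invariants themselves provide a bound, if they are summed over all $spin^c$ structures. The sum is
\[
\gS(M):=-\lambda(M)-\sum_{h\in H_1(M,\Z)}\frac{(K+2r_h)^2+\#\cV}{8},
\]
where $\lambda(M)$ is the Casson--Walker invariant in the normalization of \cite{NN}, and $r_h$ is the rational cycle of class $h$ with coefficients in $[0,1)$.

\medskip\noindent{\bf Main Theorem}\quad{\sl Let $(X,0)$ be any normal surface singularity whose link $M$ is a rational homology sphere, and let $(X_{ab},0)$ be its universal abelian cover. Then
\[
p_g(X)\le p_g(X_{ab})\le 2\,\gS(M)-\sum_v p_v ,
\]
where $v$ runs over the nodes of the graph and the $p_v$ are explicit non-negative integers. In particular, if $M$ is an integral homology sphere, then
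\[
p_g\le 2\Bigl(-\lambda(M)-\frac{K^2+\#\cV}{8}\Bigr)-\sum_vp_v ,
\]
and $p_v$ is the geometric genus of the Brieskorn--Hamm singularity whose exponents are the splice weights at $v$.}\medskip

For splice quotients $p_g(X_{ab})=\gS(M)$, so over $\C$ the best constant lies between 1 and 2. We do not determine it. In particular, we neither prove nor disprove $(*)$ for complex singularities with integral homology sphere links. However, our proof works over any algebraically closed field, and in that setting the result is sharp.

\medskip\noindent{\bf Theorem A}\quad{\sl In every characteristic $p>0$ there are hypersurface singularities with integral homology sphere graphs which violate $(*)$. For $p=2$ they give equality in the Main Theorem, and $p_g/\gS(M)$ is arbitrarily close to $2$.}\medskip

The conjecture in \cite{NN} came from the search for a topological upper bound which Gorenstein singularities attain. Our last result shows that this can fail even when all Gorenstein singularities with a given link have the same $p_g$.

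\medskip\noindent{\bf Theorem B}\quad{\sl For each odd $b\ge3$ there is an integral homology sphere $M$ with $\gS(M)=(5b-1)/2$, such that the maximal $p_g$ of a complex singularity with link $M$ is $(3b-1)/2$, while every Gorenstein one has $p_g=(b+3)/2$.}\medskip

This should be compared with the graph studied in \cite{NO2}. There the maximum equals $\gS(M)$, and both Gorenstein and non-Gorenstein singularities reach it.

Our proof removes the nodes of the graph one at a time, as Neumann--Wahl \cite{NW2} and Okuma \cite{O} did for singularities given by splice equations. Having no equations, we count the possible leading terms of a 2--form with poles. The Seiberg--Witten invariants count the same terms with integer weights, by a theorem of L\'aszl\'o, Nagy and N\'emethi \cite{LNN}. A symmetry shows that these weights have average $1/2$ in the relevant range.

Section 2 recalls the formula of \cite{LNN}. Section 3 derives from it a recursion for $\gS(M)$, whose proof is completed in Appendix A. The Main Theorem is proved in section 4, and Theorems A and B in sections 5 and 6.

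\section{The link and its normalized Seiberg--Witten invariants}

\gsub{Notation}\label{not}
Fix a good resolution $\tX\to X$ with exceptional divisor $E=\sum_{v\in\cV}E_v$. Its graph $\Gamma$ is a tree and each $E_v$ is rational. Let $\delta_v$ be the degree of $v$, and $\cN$ the set of \emph{nodes}, the vertices with $\delta_v\ge3$. Let $I$ be the intersection matrix, and set
\[
\ell_{vw}:=-I^{-1}_{vw}>0,\qquad E_w^*:=\sum_v\ell_{vw}E_v .
\]
Then $|\det I|\,\ell_{vw}$ is the absolute value of the determinant of the complement of the path $[v,w]$, see \cite[5.1]{NN}. From this and from definiteness,
\begin{equation}\label{ell}
\ell_{vw}\ell_{uu}=\ell_{vu}\ell_{uw}\ \text{ for } u\in[v,w],\qquad
\ell_{vw}^2\le\ell_{vv}\ell_{ww}.
\end{equation}
The $E_w^*$ generate the dual lattice $L'$ of $L=\bigoplus\Z E_v$, and $H:=H_1(M,\Z)=L'/L$. For $h\in H$, let $r_h\in L'$ be its representative with all coefficients in $[0,1)$.

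\gsub{The normalized invariants}
Define integers $z(l')$ by the Taylor expansion
\[
\prod_{v\in\cV}(1-{\bf t}^{E_v^*})^{\delta_v-2}=\sum_{l'}z(l')\,{\bf t}^{l'} .
\]
Let $Z_K=E+\sum_v(\delta_v-2)E_v^*$ be the rational cycle numerically equivalent to $-K$. We index the $spin^c$ structures $\sigma_h$ by $H$ as in \cite{LNN}, with $\sigma_0=\sigma_{can}$. We keep the sign of $\ssw^0_M$ used in \cite{NN}, which is opposite to that of \cite{LNN}. The next result rests on \cite{N3}.

\gsub{Theorem}\label{lnn}\cite{LNN}\quad{\sl For each $h\in H$,
\[
\ssw^0_M(\sigma_h)-\frac{(K+2r_h)^2+\#\cV}{8}=\sum z(l'),
\]
where the sum is over all $l'\in L'$ with $[Z_K-l']=h$ and $l'\not\ge Z_K-r_h$.}\medskip

Since $\sum_h\ssw^0_M(\sigma_h)=-\lambda(M)$ \cite[section 3]{NN}, the left hand sides add up to $\gS(M)$. Put $a:=Z_K-E-l'=\sum a_vE_v$. The condition $l'\not\ge Z_K-r_h$ says that $a_v\ge0$ for some $v$. Hence
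\begin{equation}\label{count}
\gS(M)=\sum_{l':\ a_v\ge0\text{ for some }v}z(l').
\end{equation}
By the next lemma it is enough to test the nodes.

\gsub{Lemma}\label{nodes}{\sl Let $a=\sum c_wE_w^*$ with $c_w\le\delta_w-2$ for all $w$. If $a_v<0$ for all $v\in\cN$, then $a_v<0$ for all $v\in\cV$.}

\begin{proof}
Let $C$ be a component of $\Gamma\setminus\cN$, with intersection matrix $I_C$. The $w$--entry of $-I_C(a|_C)$ is $c_w$ plus the coefficients of $a$ at the nodes adjacent to $w$. So this vector is non-positive and non-zero. All entries of $-I_C^{-1}$ are positive.
\end{proof}

\section{Invariants computed from the plumbing graph}

\gsub{The groups of a branch}\label{groups}
A \emph{branch} at a node $v$ is a component $B$ of $\Gamma\setminus\{v\}$. Let $G_B$ be the abelian group with generators $g_w$, $w\in B\cup\{v\}$, and relations
\[
\sum_{w'}I_{ww'}\,g_{w'}=0\qquad(w\in B).
\]
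This is the first homology of the part of $M$ plumbed along $B$. The quotient $G_B/\Z g_v$ is finite, so the homomorphism
\[
\deg\colon G_B\to\Q,\qquad g_w\mapsto\ell_{vw}/\ell_{vv}
\]
has finite kernel, say of order $\tau_B$. Its image is $\epsilon_B\Z$, where $1/\epsilon_B$ is a positive integer. We write $x<0$ for $\deg x<0$, and similarly for other inequalities. All series will be expanded in decreasing powers of $t$. Set
\[
\eta_B(t):=\sum_{x\in G_B,\ x<0}t^{\deg x}=\frac{\tau_B}{t^{\epsilon_B}-1}.
\]
By a \emph{polynomial} we mean a finite integral combination of powers $t^d$ with rational $d\ge0$. Thus $(t-1)\eta_B$ is a polynomial.

Let $B_1,\dots,B_m$ be the other branches at $v$, so $m=\delta_v-1$. Let $G_B^c$ be the quotient of $\bigoplus G_{B_i}$ in which the $m$ copies of $g_v$ are identified. It inherits $\deg$. Define
\[
Y_B:=\{x_1+\dots+x_m+c\,g_v:\ x_i\in G_{B_i},\ x_i<0,\ c\le m-1\}\subset G_B^c ,
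\]
and let $Y_B^+$ be the finite set of its non-negative elements.

If $B$ contains no node, we call it a \emph{leg}. Then $G_B$ is freely generated by $g_w$, where $w$ is the end vertex. Otherwise let $u$ be the node of $B$ nearest to $v$, and let $B^*$ be the branch at $u$ containing $v$. The relations along $[u,v]$ eliminate, one after another, all generators on this path except $g_u$. Therefore
\begin{equation}\label{ident}
G_B=G^c_{B^*},\qquad\text{and likewise}\qquad G_{B^*}=G_B^c .
\end{equation}
By \eqref{ell}, the degree on $G_B$ is $\ell_{vu}/\ell_{vv}$ times the degree on $G^c_{B^*}$. In particular the two degrees have the same sign.

\gsub{Lemma}\label{Y}{\sl $Y_B$ contains all negative elements of $G_B^c$, and
\[
(t-1)^{m-1}\prod_{i=1}^m\eta_{B_i}(t)=\sum_{y\in Y_B}t^{\deg y}.
\]}
\begin{proof}
The set $R_i=\{x\in G_{B_i}:-1\le\deg x<0\}$ represents the cosets of $\Z g_v$. So each $y\in G_B^c$ is uniquely $\sum x_i+c\,g_v$ with $x_i\in R_i$ and $c\in\Z$, and $y\in Y_B$ if and only if $c\le m-1$. If $c\ge m$ then $y\ge0$. The formula follows from $\eta_{B_i}=(1-t^{-1})^{-1}\sum_{x\in R_i}t^{\deg x}$.
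\end{proof}

\gsub{Subtrees and their series}\label{sub}
A \emph{subtree} is a set $\Delta\subset\cN$ containing every node which lies between two of its elements. A branch is \emph{free} if it does not meet $\Delta$. A node $v\in\Delta$ is an \emph{end} of $\Delta$ if at most one branch at $v$ is not free. For $v\in\Delta$ put
\[
\varphi_v^\Delta(t):=(t-1)^{\delta_v-2}\prod_{B\text{ free at }v}\eta_B(t).
\]
For $d\in\Q^\Delta$, let $z_\Delta(d)$ be the product over $v\in\Delta$ of the coefficients of $t^{d_v}$ in $\varphi^\Delta_v$. Set $a_v(d):=\sum_{w\in\Delta}\ell_{vw}d_w$ and
\[
\gS(\Delta):=\sum_{d:\ a_v(d)\ge0\text{ for some }v\in\Delta}z_\Delta(d),\qquad\gS(\emptyset):=0 .
\]
The sum is finite, since the exponents of each $\varphi_v^\Delta$ are discrete and bounded above.

In \eqref{count}, group the factor of each end vertex of $\Gamma$ with that of the nearest node. By \eqref{ell} and Lemma \ref{nodes} this gives
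\begin{equation}\label{SN}
\gS(M)=\gS(\cN).
\end{equation}
At the other extreme we define $p_v:=\gS(\{v\})$. By Lemma \ref{Y}, for any branch $B$ at $v$,
\begin{equation}\label{pv}
p_v=\#\{(x,y)\in G_B\times Y_B^+:\ -\deg y\le\deg x<0\}.
\end{equation}

Finally, for a branch $B$ at $v\in\Delta$, set $\psi_B^\Delta:=\eta_B$ if $B$ is free, and otherwise
\[
\psi_B^\Delta(t):=\prod_{w\in B\cap\Delta}\varphi_w^\Delta\bigl(t^{\ell_{vw}/\ell_{vv}}\bigr).
\]
Let $\kappa_B^\Delta$ be the largest exponent of $\psi_B^\Delta$. Suppose that $B$ is not free. Take $u$ and $B^*$ as in \ref{groups}, and put $\theta=\ell_{vu}/\ell_{vv}$. Then, by \eqref{ell},
\begin{equation}\label{psi}
\psi_B^\Delta(t)=(t^\theta-1)^{\delta_u-2}\prod_{B'}\psi^\Delta_{B'}(t^\theta),\qquad
\kappa_B^\Delta=\theta\Bigl(\delta_u-2+\sum_{B'}\kappa^\Delta_{B'}\Bigr),
\end{equation}
where $B'$ runs over the branches at $u$ other than $B^*$.

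The next lemma is a form of the symmetry of the Alexander polynomial. It is the source of the factor two.

\gsub{Lemma}\label{half}{\sl $f_B^\Delta:=\psi_B^\Delta-\eta_B$ is a polynomial, $\kappa_B^\Delta\ge-\epsilon_B$, and
\[
\#\{x\in G_B:\ 0\le\deg x\le\kappa_B^\Delta\}=2f_B^\Delta(1).
\]}
\begin{proof}
We prove the first claim by induction on $\#(B\cap\Delta)$; it is trivial if $B$ is free. Substitute $\psi_{B'}=\eta_{B'}+f_{B'}$ in \eqref{psi} and expand. The term containing no $f_{B'}$ is $\eta_B$ plus a polynomial, by Lemma \ref{Y} and \eqref{ident}. Every other term has at most $\delta_u-2$ factors $\eta_{B'}$, so it is a polynomial.

Now drop the indices. The first claim gives $\kappa\ge-\epsilon$. By \eqref{psi} and induction, $\kappa$ is the degree of an element of $G_B$, so $\kappa\in\epsilon\Z$.

The function $\psi$ is a constant times a product of factors $(t^e-1)^{\pm1}$. It has a simple pole at $t=1$, so the number of factors is odd. Hence $e^{-\kappa s/2}\psi(e^s)$ is an odd function of $s$. On the other hand,
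\[
\psi(e^s)=\frac{\tau}{\epsilon s}+\Bigl(f(1)-\frac\tau2\Bigr)+O(s).
\]
So $f(1)-\tau/2=\tau\kappa/2\epsilon$, that is, $2f(1)=\tau(\kappa/\epsilon+1)$.
\end{proof}

\gsub{Proposition}\label{rec}{\sl Let $v$ be an end of the subtree $\Delta$, and let $B$ be a branch at $v$ containing $\Delta\setminus\{v\}$. Then
\[
\gS(\Delta)=\gS(\Delta\setminus\{v\})+p_v+\#Y_B^+\cdot f_B^\Delta(1).
\]}
The proof is given in Appendix A.

\gsub{Integral homology spheres}\label{zhs}
Assume that $H=0$. Then $G_B\cong\Z$, since it is the homology of a knot complement. Also $1/\epsilon_B$ is the determinant $\alpha_B$ of $B$, ie, the splice weight. So
\[
\varphi_v^{\{v\}}=(t-1)^{\delta_v-2}\Big/\prod_B(t^{1/\alpha_B}-1).
\]
Substitute $t=s^{-\prod\alpha_B}$. The result is $s^{-a}$ times the Hilbert series of the Brieskorn--Hamm ring $R$ with exponents $\alpha_B$, where $a$ is the $a$--invariant of $R$. Hence $p_v=\dim R_{\le a}$, which is the geometric genus of $R$. In this case Proposition \ref{rec} amounts to the splicing formula of \cite[section 6]{NW2}.

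\section{Analytic invariants and the main theorem}

\gsub{Definitions}\label{def}
In this section $X$ is the spectrum of a complete normal two-dimensional local algebra over an algebraically closed field of any characteristic. We assume that it has a good resolution as in \ref{not}, and $M$ denotes the plumbed manifold of $\Gamma$. Over $\C$, passing to the completion does not change the cohomology groups below.

For each $h\in H$ fix a line bundle $\cL_h$ on $\tX$ numerically equivalent to $-r_h$. Over $\C$ one can take the eigensheaves of the universal abelian cover. Then $\cL_0=\cO_{\tX}$ and $p_g(X_{ab})=\sum_hh^1(\cL_h)$, see \cite{N4,O}. So the Main Theorem is a special case of the following statement.

\gsub{Theorem}\label{main}{\sl $\displaystyle\sum_{h\in H}h^1(\tX,\cL_h)\le2\,\gS(M)-\sum_{v\in\cN}p_v$.}

\gsub{Forms and their poles}
Set $\mathcal K_h:=\omega_{\tX}\otimes\cL_h^{-1}$ and $\cW_h:=H^0(\tX\setminus E,\mathcal K_h)$. The coefficients of $r_h$ lie in $[0,1)$, so $H^1(\mathcal K_h)=0$ in any characteristic \cite[Theorem 10.4]{Ko}. Thus Laufer's duality \cite{La} takes the form
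\begin{equation}\label{dual}
\cW_h/H^0(\tX,\mathcal K_h)=H^1_E(\mathcal K_h)=H^1(\tX,\cL_h)^* .
\end{equation}

Let $0\ne\omega\in\cW_h$. Write ${\rm div}(\omega)=D-\sum m_vE_v$, where $D$ is effective and has no exceptional component. Put
\[
a:=r_h+\sum_v(m_v-1)E_v,\qquad c_w:=\delta_w-2-D\cdot E_w .
\]
Then $\omega$ has a pole along $E_v$ if and only if $a_v\ge0$. Since $D\equiv K+E+a$ and $(K+E)\cdot E_w=\delta_w-2$, we have $a=\sum c_wE_w^*$. By Lemma \ref{nodes}, a form with no pole at the nodes is regular.

\gsub{Leading terms}
Let $B$ be a branch at a node $v$, let $v'\in B$ be adjacent to $v$, and let $P_B=E_v\cap E_{v'}$. Fix local equations $\xi,\xi'$ of $E_v,E_{v'}$ at $P_B$, and a local generator of each $\mathcal K_h$. Then $\omega$ is a Laurent series in $\xi,\xi'$.

Let $k_B\ge0$ be the local intersection number of $D$ and $E_v$ at $P_B$. The monomial $\xi^{-m_v}\xi'^{\,k_B-m_{v'}}$ occurs in $\omega$ with non-zero coefficient. We call it the \emph{leading monomial} of $\omega$ at $B$. Define
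\[
x_B:=\sum_{w\in B}c_wg_w-k_Bg_v\in G_B,\qquad
y_B:=\sum_{w\notin B}c_wg_w+k_Bg_v\in G_B^c .
\]
The following facts are immediate; the second uses $D\cdot E_v\ge\sum_{B'}k_{B'}$.
\begin{gather}
a_v=\ell_{vv}(\deg x_B+\deg y_B),\label{av}\\
y_B=\sum_{B'\ne B}x_{B'}+c\,g_v\quad\text{for some }c\le\delta_v-2,\label{yB}\\
x_B<0\quad\text{if $B$ is a leg.}\label{leg}
\end{gather}

\gsub{Lemma}\label{lead}{\sl The pair $(x_B,y_B)$ determines $h$ and the leading monomial at $B$.}

\begin{proof}
The rule $g_w\mapsto[E_w^*]\in H$ defines homomorphisms on both groups, and the images of $x_B$ and $y_B$ add up to $[a]=h$. Then \eqref{av} gives $a_v$, hence $m_v$.

Next, map $G_B^c$ to $\Q$ by $g_w\mapsto\ell_{v'w}$. Map $G_B$ to $\Q$ by the same rule, except that $g_v\mapsto\ell_{v'v}+1$. Both maps respect the relations; the extra 1 is needed for the relation at $v'$. The images of $x_B$ and $y_B$ add up to $a_{v'}-k_B$. This gives $m_{v'}-k_B$.
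\end{proof}

\gsub{Lemma}\label{edge}{\sl Let $B$ be a branch at $v$ which is not a leg, with $u$ and $B^*$ as in \ref{groups}.

{\rm(a)} $\deg x_B\le\deg y_{B^*}$ in $G_B$.

{\rm(b)} If $a_v\ge0$ and $a_u<0$, then $x_B<0$.}

\begin{proof}
Put $b_v=k_B$, $b_u=k_{B^*}$, and $b_w=D\cdot E_w$ for $w$ strictly between $v$ and $u$. These numbers are non-negative. By the definitions and \eqref{ident},
\[
x_B=y_{B^*}-\sum_{w\in[v,u]}b_wg_w\ \text{ in }G_B,\qquad
x_{B^*}=y_B-\sum_{w\in[v,u]}b_wg_w\ \text{ in }G_{B^*}.
\]
This proves (a). Write $T=\ell_{vv}\deg x_B$ and apply \eqref{av} at $u$. Using \eqref{ell} in the second line,
\begin{align*}
a_u&=\frac{\ell_{uv}}{\ell_{vv}}(a_v-T)-\sum b_w\ell_{uw}
+\frac{\ell_{uu}}{\ell_{uv}}\Bigl(T+\sum b_w\ell_{vw}\Bigr)\\
&=\frac{\ell_{uv}}{\ell_{vv}}\,a_v
+\frac{\ell_{uu}\ell_{vv}-\ell_{uv}^2}{\ell_{uv}\ell_{vv}}\,T
+\sum b_w\,\frac{\ell_{uu}\ell_{ww}-\ell_{uw}^2}{\ell_{uw}} .
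\end{align*}
If $a_v\ge0$ and $T\ge0$, then all terms are non-negative. This proves (b).
\end{proof}

\gsub{Proof of Theorem \ref{main}}
If there are no nodes, both sides vanish by Lemma \ref{nodes}. Otherwise order the nodes $v_1,\dots,v_s$ so that each $\Delta_k:=\{v_k,\dots,v_s\}$ is a subtree with $v_k$ as an end. Let $B_k$ be the branch at $v_k$ containing $\Delta_{k+1}$; for $k=s$ take any branch. Write $\kappa_k=\kappa^{\Delta_k}_{B_k}$ and $q_k=\#Y^+_{B_k}\cdot f^{\Delta_k}_{B_k}(1)$.

\smallskip\noindent{\bf Step 1}\quad Consider the finite sets
\[
Q_k:=\{(x,y)\in G_{B_k}\times Y^+_{B_k}:\ -\deg y\le\deg x\le\kappa_k\}.
\]
By \eqref{pv} and Lemma \ref{half}, $\#Q_k=p_{v_k}+2q_k$. By \eqref{SN} and Proposition \ref{rec}, $\gS(M)=\sum_k(p_{v_k}+q_k)$. Hence
\[
\sum_k\#Q_k=2\,\gS(M)-\sum_vp_v .
\]

Suppose that an element of $Q_k$ equals $(x_{B_k},y_{B_k})$ for some form. By Lemma \ref{lead} it determines a class $h$ and a monomial at $P_{B_k}$. The coefficient of this monomial is a linear function on $\cW_h$. Let $\cW'_h\subset\cW_h$ be the common kernel of all the functions obtained in this way. The codimensions of the $\cW_h'$ add up to at most $\sum_k\#Q_k$.

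By \eqref{dual}, it remains to show that every non-zero $\omega\in\cW_h'$ is regular. Fix such a form. Its leading coefficients are non-zero, so
\begin{equation}\label{notQ}
(x_{B_k},y_{B_k})\notin Q_k\quad\text{for all }k.
\end{equation}

\smallskip\noindent{\bf Step 2}\quad We prove the following statements by induction on $k$.
\begin{itemize}
\item[(i)$_k$] If $v\in\Delta_k$ and $a_v\ge0$, then $\deg x_B\le\kappa_B^{\Delta_k}$ for every branch $B$ at $v$.
\item[(ii)$_k$] If $a_{v_k}\ge0$, then $y_{B_k}<0$.
\end{itemize}

Assume (ii)$_j$ for all $j<k$, and take $v$ and $B$ as in (i)$_k$. First let $B$ be free with respect to $\Delta_k$, so that the claim is $x_B<0$. For a leg this is \eqref{leg}. Otherwise the node of $B$ nearest to $v$ is $u=v_j$ for some $j<k$, and $B^*=B_j$. If $a_u<0$, use \ref{edge}(b). If $a_u\ge0$, use (ii)$_j$ and \ref{edge}(a).

For a branch which is not free we use a second induction, on $\#(B\cap\Delta_k)$. Now $u\in\Delta_k$. If $a_u<0$, then $\deg x_B\le-\epsilon_B\le\kappa_B^{\Delta_k}$ by \ref{edge}(b) and \ref{half}. If $a_u\ge0$, then the bound holds for the branches at $u$ other than $B^*$. It follows for $B$ from \eqref{yB} at $u$, \ref{edge}(a) and \eqref{psi}. This proves (i)$_k$.

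Now let $a_{v_k}\ge0$. All branches at $v_k$ other than $B_k$ are free. So (i)$_k$ and \eqref{yB} give $y_{B_k}\in Y_{B_k}$. Moreover, \eqref{av} and (i)$_k$ give
\[
-\deg y_{B_k}\le\deg x_{B_k}\le\kappa_k .
\]
Thus $y_{B_k}\ge0$ would contradict \eqref{notQ}. This proves (ii)$_k$.

\smallskip\noindent{\bf Step 3}\quad Suppose that $\omega$ has a pole at some node, and take the largest $k$ with $a_{v_k}\ge0$. Then $x_{B_k}>0$ by (ii)$_k$ and \eqref{av}. If $k=s$, this contradicts (i)$_s$, since $B_s$ is free. If $k<s$, the node of $B_k$ nearest to $v_k$ has a larger index, so it contradicts \ref{edge}(b). Hence $\omega$ has no pole at the nodes, and it is regular.\qed

\gsub{Remarks}
(1) Step 1 shows that $\gS(M)\ge\sum p_v\ge0$. If $\gS(M)=0$, then $(X_{ab},0)$ is rational.

(2) Let $F$ be the Milnor fiber of a smoothing of a Gorenstein singularity with $H=0$. The identity $\sigma(F)+8p_g+K^2+\#\cV=0$ (see \cite[4.4]{NN}) turns the theorem into
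\[
\sigma(F)\ge16\lambda(M)+K^2+\#\cV+8\sum_vp_v .
\]

(3) For the graph of \cite{NO2}, $\gS(M)=3$ and our bound is 4. This agrees with the path bound computed there.

\section{Some hypersurface singularities in positive characteristic}

\gsub{Notation}
We work over an algebraically closed field of characteristic $p>0$. Fix $m\ge3$, with $p\nmid m(m-1)$ if $p$ is odd, and $m\equiv3\pmod4$ if $p=2$. Put $g=(p-1)(m-1)/2$, and consider
\[
X:\qquad z^p=x^m+xy^{p(m-1)}+y^{pm+1}.
\]

\gsub{The resolution}
Let $X'$ be the strict transform of $X$ under the blowup with weights $(p,1,m)$, and let $C$ be its exceptional curve. In the chart $x=y^px_1$, $z=y^mz_1$, the surface is
\[
z_1^p=x_1^m+x_1+y .
\]
It is smooth, and $C=\{y=0\}$.

Exactly one point of $C$ lies outside this chart. Near it we use the toric coordinates $u=z^p/x^m$, $t=x^iz^j$ and $y_1=y/t$, where $pi+mj=1$. The equation becomes
\[
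u=1+(y_1^pu^j)^{m-1}+ty_1(y_1^pu^j)^m .
\]
So $t,y_1$ are local coordinates on $X'$, and $C=\{t=0\}$. Hence $X'$ is smooth and $X$ is normal. The divisor of $y=ty_1$ shows that $C^2=-1$.

The curve $C$ is a purely inseparable cover of the $x_1$--line, so it is rational and unibranch. Its singular points lie over the zeros of $mx_1^{m-1}+1$. For odd $p$ these zeros are simple, and we get $m-1$ cusps of type $(2,p)$. For $p=2$ the polynomial is $(x_1^g+1)^2$ with $g$ odd, and we get $g$ cusps of type $(2,3)$. In both cases $C$ has arithmetic genus $g$.

\gsub{The Casson invariant}
Say that $C$ has $n$ cusps of type $(2,q)$. Then $M$ is the $(-1)$--surgery on the connected sum of $n$ torus knots of type $(2,q)$, so $H=0$. Casson's surgery formula gives $-\lambda(M)=n(q^2-1)/8$. On $X'$ we have $K\equiv-(2g-1)C$. Therefore
\[
\gS(M)=\frac{g(g-1)}2+\frac{n(q^2-1)}8 .
\]

\gsub{The geometric genus}
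Since $X$ is Gorenstein, $p_g$ is the colength of the ideal of functions of order at least $2g-1$ along $C$. The initial form of the equation is irreducible of weight $pm>2g-1$. So $p_g$ is the number of monomials of weight less than $2g-1$.

Each $s<2g-1$ in the semigroup $\langle p,m\rangle$ is the weight of one monomial in $x,z$, and this can be multiplied by $2g-1-s$ powers of $y$. By the symmetry of the semigroup, the numbers $2g-1-s$ are its gaps. Their sum is known \cite{BS}, and we get
\[
p_g=\frac{g(g-1)}2+\frac{(p^2-1)(m^2-1)}{24}.
\]

\gsub{Proof of Theorem A}
For odd $p$,
\[
p_g-\gS(M)=(p^2-1)(m-1)(m-2)/24>0 .
\]
For $p=2$ we find $p_g=g^2$ and $\gS(M)=g(g+1)/2$. For $g\ge3$ the graph has $g$ nodes with weights $(2,3,7)$, and one node with all weights 1. By \ref{zhs}, $\sum p_v=g$. Hence $p_g=2\gS(M)-\sum p_v$, and $p_g/\gS(M)=2g/(g+1)$.\qed

\section{Some complex singularities with two nodes}

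\gsub{The graphs}
Fix coprime integers $2\le a<b$, and put $\gamma=(a-1)(b-1)/2$. The minimal embedded resolution graph of $x^a=y^b$ is a chain with one $(-1)$--vertex. Change this decoration to $-7$, and join the vertex to a new $(-1)$--vertex which carries two legs, $-2$ and $-3$. Call the result $\Gamma_{a,b}$.

Its link is an integral homology sphere, with splice weights $(1,a,b)$ and $(2,3,6ab+1)$. The graph $\Gamma_{2,3}$ appears in \cite{NW2} as an example which violates the semigroup condition. By \ref{zhs} the two nodes have $p_v=0$ and $p_v=ab$. The last term in Proposition \ref{rec} is the product of the numbers of gaps of $\langle2,3\rangle$ and $\langle a,b\rangle$. So
\[
\gS(M)=\gamma+ab .
\]
The graph supports Gorenstein singularities, by \cite{PP}. Theorem B is the case $a=2$ of the next result.

\gsub{Proposition}{\sl The maximal geometric genus of a complex singularity with graph $\Gamma_{a,b}$ is $\gamma+b$. If $\gcd(a-1,b-1)=1$, then every Gorenstein singularity with this graph has $p_g=\gamma+2$.}

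\begin{proof}
Fix any analytic structure, and blow down the three new curves. The $(-7)$--curve becomes a rational curve $C$ with one ordinary cusp and $C^2=-1$. Two chains, with determinants $a$ and $b$, meet it at smooth points $P\ne Q$. Contract them to obtain a surface $Z$. Its singularities are cyclic quotients, so $p_g=h^1(\cO_Z)$.

\smallskip\noindent{\bf Step 1}\quad Put $J_n=\cO_Z(-nC)$ and $\cF_n=J_n/J_{n+1}$ for $n\ge0$. The usual local computation at $P$ and $Q$ (cf \cite[section 6]{TW}) gives $\cF_n=\cO_C(\lfloor nD\rfloor)$. Here $D$ is a $\Q$--divisor of degree $1/ab$, supported at smooth points. It has denominator $a$ at $P$ and $b$ at $Q$, and is integral elsewhere. Write
\[
\lfloor nD\rfloor=nD-\tfrac iaP-\tfrac jbQ,\qquad0\le i<a,\quad0\le j<b .
\]
Then $n=ab\deg\cF_n+ib+ja$. So $\deg\cF_n\ge-1$, with equality exactly for the $\gamma$ gaps of $\langle a,b\rangle$. Also $\deg\cF_n=0$ exactly for the $ab$ numbers $n=ib+ja$.

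The group ${\rm Pic}^0(C)\cong\C$ is uniquely divisible. Let $\alpha$ and $\beta$ be the classes of $(abD-P)/a$ and $(abD-Q)/b$. They are not both zero, because $a\alpha-b\beta=[Q-P]\ne0$. The class of $\cF_{ib+ja}$ is $i\alpha+j\beta$.

Since $H^1(J_n)=0$ for $n\gg0$,
\begin{equation}\label{box}
p_g\le\sum_nh^1(\cF_n)=\gamma+\#\{(i,j):\ 0\le i<a,\ 0\le j<b,\ i\alpha+j\beta=0\},
\end{equation}
with equality if all the maps $H^0(J_n)\to H^0(\cF_n)$ are onto. A line contains at most $b$ points of this rectangle, so $p_g\le\gamma+b$. (By contrast, $\gS(M)$ counts the whole rectangle.)

\smallskip\noindent{\bf Step 2}\quad Let $w$ be the end vertex of the chain at $Q$. Attach to $E_w$ a rational curve $A$ with $A^2=-\ell_{ww}$. Then $E_w^*+A$ is orthogonal to all its components, so by Winters' theorem \cite{W} it is a fiber of a fibration. A neighborhood of $E$ in this fibration is an analytic structure with a function $f$ of order $a$ along $C$.

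Thus $H^0(\cF_a)\ne0$, so $\beta=0$. Then $H^1(\cF_n)=0$ for $n\ge ab$, hence $H^1(J_n)=0$ for $n\ge ab$. So the sections of $\cF_n$ lift for $n\ge ab$. For $n<ab$ they are spanned by powers of $f$, so they lift too. By \eqref{box}, $p_g=\gamma+b$.

\smallskip\noindent{\bf Step 3}\quad By duality, $H^1(\cO_Z/J_n)^*$ consists of the classes of the 2--forms with a pole of order at most $n$ along $C$. Assume that $X$ is Gorenstein. The pole order of a generating form along $C$ is the coefficient of $Z_K$ there. This is $n_0+1$, where
\[
n_0=2ab-a-b=(a-1)b+(b-1)a\ \ge\ ab .
\]
Hence $H^1(\cF_{n_0})\ne0$, and $p_g>h^1(\cO_Z/J_{ab})$.

The first fact says that $(a-1)\alpha+(b-1)\beta=0$. If $\gcd(a-1,b-1)=1$, this line contains only two points of the rectangle, so $p_g\le\gamma+2$. Moreover $H^0(\cF_n)=0$ for $0<n<ab$. Thus $h^0(\cO_Z/J_{ab})=1$, while $\chi(\cO_Z/J_{ab})=-\gamma$. So $h^1(\cO_Z/J_{ab})=\gamma+1$, and the second fact gives $p_g=\gamma+2$.
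\end{proof}

\appendix
\section{The recursion for $\gS(\Delta)$}

We prove Proposition \ref{rec}. If $\Delta=\{v\}$, then $f_B^\Delta=0$ and the claim is the definition of $p_v$. So we assume that $\#\Delta\ge2$.

\gsub{Removing an end}\label{remove}
Let $w$ be an end of $\Delta$, let $u\in\Delta$ be the next node, and put $\theta=\ell_{uw}/\ell_{uu}$. Let $\varphi_w^-$ be the part of $\varphi_w^\Delta$ with negative exponents. By Lemma \ref{Y} and \eqref{ident}, $\varphi_w^-(t^\theta)$ is the series $\eta$ of the branch at $u$ containing $w$. Therefore
\[
\varphi_u^{\Delta\setminus\{w\}}(t)=\varphi_u^\Delta(t)\,\varphi_w^-(t^\theta).
\]
Given $d\in\Q^\Delta$ with $d_w<0$, define $d'$ by deleting $d_w$ and replacing $d_u$ with $d_u+\theta d_w$. The weights $z_\Delta(d)$ over a given $d'$ add up to $z_{\Delta\setminus\{w\}}(d')$. By \eqref{ell}, $a_{w'}(d)=a_{w'}(d')$ for all $w'\ne w$ in $\Delta$, and
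\[
a_w(d)=\theta\,a_u(d)+(\ell_{ww}-\ell_{uw}^2/\ell_{uu})\,d_w .
\]
So for $d_w<0$, the inequality $a_w\ge0$ implies $a_u\ge0$.

\gsub{Lemma}\label{cancel}{\sl Let $\Delta$ be a subtree with $\#\Delta\ge2$, let $W$ be a set of ends of $\Delta$, and let $v\in W$. Consider the $d\in\Q^\Delta$ such that $d_w\ge0$ for all $w\in W$, $a_v(d)<0$, and $a_u(d)\ge0$ for some $u\in\Delta$. Then their weights $z_\Delta(d)$ add up to zero.}

\begin{proof}
We use induction on $\#(\Delta\setminus W)$. Suppose first that $W$ contains all the ends. Any other node $u\in\Delta$ has at most $\delta_u-2$ free branches, so $\varphi_u^\Delta$ is a polynomial. Hence every $d$ of non-zero weight in the sum has all its entries non-negative. This contradicts $a_v(d)<0$, so there is no such $d$.

Otherwise take an end $w\notin W$. The terms with $d_w\ge0$ add up to zero, by induction applied to $(\Delta,W\cup\{w\})$. For the terms with $d_w<0$ we use \ref{remove}. If $\Delta=\{v,w\}$, there are none. If $\#\Delta\ge3$, their sum is the corresponding sum for $(\Delta\setminus\{w\},W)$, which vanishes by induction.
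\end{proof}

\gsub{End of the proof}
Split the sum $\gS(\Delta)$ according to the sign of $d_v$. By \ref{remove}, the terms with $d_v<0$ give $\gS(\Delta\setminus\{v\})$.

Among the terms with $d_v\ge0$, Lemma \ref{cancel} with $W=\{v\}$ allows us to keep only those with $a_v\ge0$. This condition reads
\[
d_v+\sum_{w\in\Delta\setminus\{v\}}\frac{\ell_{vw}}{\ell_{vv}}\,d_w\ge0 .
\]
By Lemma \ref{Y} and the definition of $\psi_B^\Delta$, these terms add up to
\[
\sum_{y\in Y_B^+}\ \sum_{e\ge-\deg y}\bigl(\text{coefficient of $t^e$ in }\eta_B+f_B^\Delta\bigr).
\]
Here $\eta_B$ contributes $p_v$, by \eqref{pv}. The polynomial $f_B^\Delta$ contributes $\#Y_B^+\cdot f_B^\Delta(1)$.\qed

\end{document}
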